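\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\og}{\omega}
\newcommand{\ld}{\lambda}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
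\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\title{Rigidity of uniformly expanding random dynamical systems on surfaces\\ via tangent measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a uniformly expanding random walk by $C^2$ diffeomorphisms of a closed surface that preserve a smooth measure. We give a short, self-contained proof that this measure is the only nonatomic stationary measure and that every infinite orbit equidistributes. The main observation is that the tangent measures of the sample measures are products along the unstable and stable directions. They do not depend on the future, whereas the stable direction does, and this forces translation invariance. The proof does not use the theorem of Brown and Rodriguez Hertz, exponential drift, sum-product estimates, spectral gaps, entropy theory or stable manifolds.
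\end{abstract}

\section{Introduction}

A hyperbolic automorphism of the two-torus has a great many invariant measures and fractal orbit closures. Composing several automorphisms at random removes this freedom. If they generate a Zariski dense subgroup of $\mathrm{SL}_2$, then an ergodic stationary measure is finitely supported or Lebesgue, and an orbit is finite or dense; see Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM} and Benoist--Quint \cite{BQ}. Brown and Rodriguez Hertz \cite{BR} carried the exponential drift method of \cite{BQ} and of Eskin--Mirzakhani \cite{EM} over to surface diffeomorphisms. From their theorem, Chung \cite{C} derived both dichotomies under a single checkable hypothesis, uniform expansion. The purpose of this paper is to prove Chung's theorem directly.

\subsection{Main results}

Let $M$ be a closed connected surface. Let $m$ be a Borel probability measure equivalent to the Riemannian volume; nothing more is assumed about its density. Write $\Diff^2_m(M)$ for the group of $C^2$ diffeomorphisms preserving $m$. Let $\mu$ be a probability measure on this group, with convolution powers $\mu^{(n)}$, such that
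\begin{equation}\tag{*}
\int \log^+|f|_{C^2}+\log^+|f^{-1}|_{C^2}\,d\mu(f)<\infty .
\end{equation}
A probability measure $\nu$ on $M$ is \emph{stationary} if it equals $\mu*\nu=\int f_*\nu\,d\mu(f)$.

\begin{definition}
The measure $\mu$ is \emph{uniformly expanding} if, for some $N\ge1$ and $\ld>0$, we have $\int\log|D_xf\,v|\,d\mu^{(N)}(f)\ge\ld$ for every $x\in M$ and every unit vector $v\in T_xM$.
\end{definition}

We keep the lettering of \cite{C} for the two statements.

\begin{theoremC}
Let $\mu$ be uniformly expanding and satisfy (*), and let $\nu$ be an ergodic stationary measure. Then
\begin{enumerate}[label=(\alph*)]
\item the top Lyapunov exponent of $\nu$ is positive;
\item $\nu$ is finitely supported or equal to $m$.
\end{enumerate}
\end{theoremC}

\begin{theoremD}
Let $\mu$ be as in Theorem C, and let $\Gamma$ be the semigroup generated by its support. If $\Gamma x$ is infinite, then almost every random trajectory of $x$ equidistributes to $m$. In particular $\frac1n\sum_{k=1}^n\mu^{(k)}*\delta_x\to m$, and every $\Gamma$-orbit is finite or dense.
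\end{theoremD}

Theorem D of \cite{C} is the last sentence for $\mu$ uniform on a finite set. Theorems A and B of \cite{C} are applications, obtained by verifying uniform expansion in two examples. Those verifications are a separate matter and are not repeated here.

\subsection{Earlier proofs}

Chung attributes Theorem C to \cite{L}. Its proof combines the trichotomy of \cite{BR} with a Hopf argument along stable manifolds of uniform size, following Dolgopyat and Krikorian \cite{DK}. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR1,BEFR2} have extended this route to higher dimensions.

B\'enard and Zhang \cite{BZ} found a second route, through multislicing, Bourgain's sum-product theorem and a spectral gap. It removes the Ces\`aro average and allows dissipative perturbations, neither of which is done here. Their theorem for surfaces assumes that $\mu$ has compact support and that the inverse walk is also expanding. Another proof of the ergodicity of volume, based on a Kakeya estimate and an essential spectral gap, is due to DeWitt, Dolgopyat and Zhang \cite{DDZ}.

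\subsection{Idea of the proof}

Condition a nonatomic stationary measure on the past, and magnify it around a typical point by a large random factor. In the limit we obtain a random measure $\tau$ on the tangent plane. Its law is invariant under dilations and under the derivative cocycle. Combining the two, we can magnify the stable direction while keeping the unstable direction fixed. Lebesgue differentiation then shows that $\tau$ is a product along $E^u\oplus E^s$.

Now change the future. This moves $E^s$ but not $\tau$ or $E^u$. A measure that is a product in both ways, and whose stable factor has no atom at the origin, is invariant up to scalars under translations along $E^u$. This short linear argument, Proposition \ref{invariance}, replaces the exponential drift. A single finite-time distortion estimate, Lemma \ref{distortion}, then gives both absolute continuity and ergodicity.

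Several ingredients are adapted from elsewhere. Distributions of tangent measures and their recentring property come from M\"orters--Preiss \cite{MP} and Hochman \cite{H1}, who applied them to rigidity on the circle in \cite{H2}. See \cite{FFS,Ke} for the magnification of self-affine measures. Product structure obtained from an isometric direction is an idea of Einsiedler--Katok \cite{EK} and Lindenstrauss \cite{Li}, and the use of two product structures is modelled on the Kac--Bernstein theorem. Comparing two futures is basic to \cite{EM,BR,DK}. Identity \eqref{balance} is an infinitesimal form of the Ledrappier--Young formula \cite{LY}. Section \ref{margulis} is a logarithmic version of the Margulis function argument of \cite{EMar,C}, combined with Breiman's law of large numbers \cite{Br}. The tubes of Section \ref{tubes} are a finite-time substitute for Pesin's stable manifolds \cite{P}, and crossing families of tubes also appear in \cite{DDZ}.

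The results quoted without proof are textbook ones: the theorems of Birkhoff and Oseledets, the basic facts on stationary measures \cite{Ki,LQ}, Azuma's inequality, and standard theorems on covering, differentiation and Lipschitz maps \cite{Ma,Fe}. The sections are arranged as follows.
\begin{itemize}
\item Section \ref{exponent} shows that every tangent vector grows almost surely.
\item Section \ref{margulis} shows that nearby points repel each other, and draws three consequences.
\item Section \ref{rigidity} proves that $m$ is the only nonatomic stationary measure.
\item Section \ref{orbits} deduces Theorems C and D.
\end{itemize}

\section{Positive exponent}\label{exponent}

Embed $M$ smoothly in $\R^D$ and use the induced metric. Uniform expansion does not depend on the metric, since the constant $\ld$ becomes $k\ld$ when $N$ becomes $kN$. Balls $B(x,r)$ are open Euclidean balls. Let $\pi$ be the nearest point retraction onto $M$ from a closed tubular neighborhood. Let $\|f\|\ge e$ be the least common Lipschitz constant of the maps $f^{\pm1}\circ\pi$ and their derivatives, and put $\ell(f)=\log\|f\|$.

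Condition (*) says that $\ell\in L^1(\mu)$, and it passes to convolution powers. \emph{Until Section \ref{orbits} we assume that uniform expansion holds with $N=1$.}

Let $\Omega=(\supp\mu)^\Z$ and $\PP=\mu^\Z$, with shift $\sigma$. The \emph{past} of $\og\in\Omega$ is $(\og_k)_{k<0}$ and its \emph{future} is $(\og_k)_{k\ge0}$. Put
$$f^n_\og=\og_{n-1}\circ\dots\circ\og_0,\qquad \ell_k=\ell(\og_k),\qquad \cE_n(\og,x)=\frac1n\sum_{k<n}\delta_{f^k_\og x}.$$

\begin{lemma}[Uniform law of large numbers]\label{lln}
Let $X_k$ be a function of $\og_0,\dots,\og_k$ with $|X_k|\le C_0\ell_k$, and let $\eta>0$. The probability that
$$\Big|\sum_{k<n}\big(X_k-\E(X_k\mid\og_0,\dots,\og_{k-1})\big)\Big|>\eta n\qquad\text{for some }n\ge n_0$$
tends to $0$ as $n_0\to\infty$, at a rate depending only on $\mu$, $C_0$ and $\eta$.
\end{lemma}

\begin{proof}
Choose $R$ with $C_0\int_{\ell>R}\ell\,d\mu<\eta/4$, and split $X_k$ according to whether $\ell_k\le R$. Azuma's inequality handles the bounded part. The other part contributes at most $C_0\sum_{k<n}\ell_k1_{\ell_k>R}+\eta n/4$, and the strong law of large numbers applies to this bound.
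\end{proof}

\begin{proposition}[Uniform positive exponent]\label{positive}
For all $\ep,\eta>0$ there is $K$ with the following property. For every $x$ and every unit $v\in T_xM$, with probability at least $1-\eta$ the numbers $a_n=|D_xf^n_\og v|$ satisfy
$$a_j/a_k\ge K^{-1}e^{\ld(j-k)-\ep j}\qquad(0\le k\le j).$$
In particular $\liminf\frac1n\log a_n\ge\ld$ almost surely.
\end{proposition}

\begin{proof}
The variables $X_k=\log(a_{k+1}/a_k)$ have conditional expectation at least $\ld$. By Lemma \ref{lln}, with probability at least $1-\eta$ their centred sums are bounded by $\ep n/2+C$ for all $n$, where $C$ is independent of $x$ and $v$. Subtract the sums for $n=j$ and $n=k$.
\end{proof}

\section{A Margulis function}\label{margulis}

\subsection{The drift inequality}

For a probability measure $\kappa$ on $M\times M$ and an exponent $\delta\in(0,1)$, put
$$W(\kappa)=\log\int|x-y|^{-\delta}\,d\kappa(x,y).$$
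Diffeomorphisms act diagonally, and $|W(f_*\kappa)-W(\kappa)|\le\ell(f)$ when $W(\kappa)$ is finite. The logarithm is what allows us to work under (*) alone.

\begin{lemma}\label{drift}
There are $\delta,c_0,R_0>0$ such that $\int W(f_*\kappa)\,d\mu(f)\le W(\kappa)-c_0$ whenever $R_0\le W(\kappa)<\infty$.
\end{lemma}

\begin{proof}
Let $u=\log(|fx-fy|/|x-y|)$, so that $|u|\le\ell=\ell(f)$. By compactness and dominated convergence, there is $r_0>0$ such that $\int u\,d\mu\ge3\ld/4$ for $0<|x-y|<r_0$. Let $\tilde\kappa$ be the probability measure $e^{-W(\kappa)}|x-y|^{-\delta}\kappa$. Then
$$W(f_*\kappa)-W(\kappa)=\log\int e^{-\delta u}\,d\tilde\kappa\le-\delta\int u\,d\tilde\kappa+2\delta\min(\delta\ell^2,\ell).$$
For $\delta\ell\le1$ this follows from $\log t\le t-1$ and from $e^{-t}\le1-t+t^2$ on $[-1,1]$. For $\delta\ell>1$ it follows from $|u|\le\ell$.

Choose $\delta$ with $2\int\min(\delta\ell^2,\ell)\,d\mu<\ld/4$. Since $\tilde\kappa\{|x-y|\ge r_0\}\le r_0^{-\delta}e^{-W(\kappa)}$, we have $\iint u\,d\tilde\kappa\,d\mu\ge\ld/2$ once $W(\kappa)$ is large. Take $c_0=\delta\ld/4$.
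\end{proof}

\begin{corollary}\label{recurrence}
For every $\eta>0$ there is $R$ such that
$$\PP\big(\#\{k<n: W((f^k_\og)_*\kappa)>R\}>\eta n\ \text{ for some }n\ge n_0\big)\to0\qquad(n_0\to\infty),$$
uniformly on each set of measures $\kappa$ on which $W$ is bounded.
\end{corollary}

\begin{proof}
Let $R\ge2R_0$. Let $\psi$ be the $C^1$ function that vanishes below $R/2$ and whose derivative rises linearly to $1$ on $[R/2,R]$ and then stays equal to $1$. Put $W_k=W((f^k_\og)_*\kappa)$ and $X_k=\psi(W_{k+1})-\psi(W_k)$. Then $|X_k|\le\ell_k$ and
$$X_k\le\psi'(W_k)(W_{k+1}-W_k)+\min(\ell_k^2/R,\ell_k).$$
For large $R$, the conditional expectation of $X_k$ is therefore at most $-c_01_{W_k>R}+c_0\eta/2$. Since $\sum_{k<n}X_k\ge-\psi(W_0)$, Lemma \ref{lln} concludes.
\end{proof}

\subsection{Finite orbits}

Each element of $\Gamma$ permutes each finite orbit, so distinct finite orbits are disjoint. For a stationary measure, the atoms of maximal mass form a finite set, which is invariant by stationarity. Removing it and repeating, we see that every atom lies on a finite orbit. In particular, an ergodic stationary measure with an atom is finitely supported. Let $\cA$ be the set of nonatomic stationary probability measures.

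\begin{proposition}\label{countable}
There are at most countably many finite orbits. Hence almost every ergodic component of a measure in $\cA$ belongs to $\cA$.
\end{proposition}

\begin{proof}
If $O\ne O'$ are finite orbits, the uniform measure $\kappa$ on $O\times O'$ is invariant, so $W(\kappa)<R_0$ by Lemma \ref{drift}. Thus $\dist(O,O')^{-\delta}\le e^{R_0}|O||O'|$. By compactness there are finitely many orbits of each cardinality.
\end{proof}

\begin{proposition}\label{empirical}
Let $x_0$ have infinite orbit, and let $\mathcal U\supset\cA$ be a weak-* open set of probability measures. Then $x_0$ has a neighborhood $V$ such that
$$\sup_{x\in V}\PP\big(\cE_n(\og,x)\notin\mathcal U\text{ for some }n\ge n_0\big)\to0\qquad(n_0\to\infty).$$
\end{proposition}

\begin{proof}
The family of sets $\mathcal U$, open or not, for which the conclusion holds is stable under finite intersections. It contains two kinds of closed sets.

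First, it contains $\{\theta:|(\mu*\theta)(\varphi)-\theta(\varphi)|\le\eta\}$ for each $\varphi\in C(M)$ and $\eta>0$. This is Lemma \ref{lln} with $X_k=\varphi(f_\og^{k+1}x)$.

Second, for each finite orbit $O$ and $\eta>0$, it contains $\{\theta:\theta(U)\le\eta\}$ for some open $U\supset O$. This is Corollary \ref{recurrence}, applied to the product of $\delta_x$ with the uniform measure on $O$.

A measure lying in all these closed sets is stationary and gives no mass to finite orbits, so it belongs to $\cA$. By compactness, finitely many of them have their intersection inside $\mathcal U$.
\end{proof}

\subsection{Sample measures}

Let $\nu$ be stationary. We recall the standard construction; see \cite{Ki,LQ,BQ}. The \emph{sample measures} $\nu_\og=\lim(\og_{-1}\circ\dots\circ\og_{-n})_*\nu$ exist almost surely by martingale convergence. They depend only on the past, have mean $\nu$, and satisfy $(\og_0)_*\nu_\og=\nu_{\sigma\og}$.

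On $Z=\Omega\times M$, the measure $d\hat\nu=d\nu_\og(x)\,d\PP(\og)$ is invariant under $F(\og,x)=(\sigma\og,\og_0x)$, and it is ergodic if $\nu$ is. Under $\hat\nu$, the future is independent of the past and $x$. We always write $z=(\og,x)$.

\begin{proposition}[Positive dimension]\label{dimension}
If $\nu\in\cA$, there is $C$ such that $\int-\log\nu_\og(B(x,r))\,d\hat\nu\ge\frac\delta2\log\frac1r-C$ for all $r\in(0,1)$.
\end{proposition}

\begin{proof}
Take $R$ from Corollary \ref{recurrence} with $\eta=1/4$, and fix $r$. The diagonal is $\nu\times\nu$-null. So $\nu\times\nu\le\kappa+\kappa'$, where $\kappa$ is a probability measure with $W(\kappa)<\infty$ and $\kappa'$ has mass at most $r^\delta$. If $W((f_\og^k)_*\kappa)\le R$, then $\theta=(f^k_\og)_*\nu$ satisfies
$$(\theta\times\theta)\{|x-y|<r\}\le(e^R+1)r^\delta.$$
By the corollary, this happens with probability at least $1/2$ for infinitely many $k$. The condition on $\theta$ is closed, and $(f^k_\og)_*\nu$ converges in law to $\nu_\og$. Hence $\nu_\og$ satisfies it with probability at least $1/2$. Apply Jensen's inequality to each such $\nu_\og$.
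\end{proof}

\section{Measure rigidity}\label{rigidity}

\subsection{Main statement}

\begin{proposition}[Measure rigidity]\label{main}
$\cA=\{m\}$.
\end{proposition}

Through Section \ref{ac} we fix an ergodic $\nu\in\cA$, with Lyapunov exponents $\ld_1\ge\ld_2$. Proposition \ref{positive} gives $\ld_1>0$. When $\ld_1>\ld_2$, the theorem of Oseledets gives an invariant splitting $T_xM=E^u(z)\oplus E^s(z)$, whose angle decays at most subexponentially along orbits. The line $E^u$ depends only on $x$ and the past, and $E^s$ only on $x$ and the future. If $\ld_2\le0$, vectors in $E^s$ do not grow exponentially, so Proposition \ref{positive} gives
\begin{equation}\label{random}
\PP\big(E^s(\og,x)=E\big)=0\qquad\text{for $\nu$-a.e.\ $x$ and every line $E\subset T_xM$.}
\end{equation}

\subsection{Tangent measures}

Put $\phi(v)=\max(0,1-|v|)$. Let $\cM$ be the Polish space of Radon measures $\tau$ on $\R^D$ with $\tau(\phi)=1$, with the vague topology. Write $[\tau]=\tau/\tau(\phi)$, and write $\tau-v$ for the image of $\tau$ under translation by $-v$. Define
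$$w_t(z)=\int\phi\big(e^t(y-x)\big)\,d\nu_\og(y),$$
and let $\tau_t(z)\in\cM$ be the image of $\nu_\og/w_t(z)$ under $y\mapsto e^t(y-x)$. Let $P_L$ be the law of $(z,\tau_t(z))$, where $z$ has law $\hat\nu$ and $t$ is independent and uniform in $[0,L]$.

\begin{lemma}\label{tangent}
Along some sequence $L_i\to\infty$, the laws $P_{L_i}$ converge to a probability measure $P$ on $Z\times\cM$. Almost surely $\tau$ is carried by $T_xM$ and $0\in\supp\tau$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item The law of $z$ is $\hat\nu$, and the future is independent of the triple (past, $x$, $\tau$).
\item $P$ is invariant under the dilations $(z,\tau)\mapsto(z,[(e^t)_*\tau])$, and $0<\int-\log\tau(\phi(e\,\cdot))\,dP<\infty$.
\item $P$ is invariant under $\hat F(z,\tau)=(Fz,[(D_x\og_0)_*\tau])$, and $\int\log\tau(\phi\circ D_x\og_0)\,dP=0$.
\item Let $\mathcal B$ be a Borel set. Suppose that for $P$-a.e.\ $(z,\tau)$ we have $(z,[\tau-v])\in\mathcal B$ for $\tau$-a.e.\ $v$. Then $P(\mathcal B)=1$.
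\end{enumerate}
\end{lemma}

\begin{proof}
For any probability measure $\theta$ on $\R^D$, and any $r>0$ and $R\ge1$,
\begin{equation}\label{cover}
\int\frac{\theta(B(x,Rr))}{\theta(B(x,r))}\,d\theta(x)\le CR^D.
\end{equation}
Indeed, in a grid of cubes of diameter $r/2$, each cube contributes at most the mass of its $Rr$-neighborhood, and these neighborhoods have overlap $O(R^D)$.

We have $\frac12\nu_\og(B(x,e^{-t}/2))\le w_t(z)\le\nu_\og(B(x,e^{-t}))$. So \eqref{cover} shows that $\log w_t$ is integrable, locally uniformly in $t$, and that $\tau_t(B(0,R))$ and $1/\tau_t(\phi(R\,\cdot))$ have expectation $O(R^D)$, uniformly in $t$. The first of these bounds gives tightness, and the second gives $0\in\supp\tau$ in the limit. The limit is carried by $T_xM$ because $e^t(M-x)$ converges to this plane. Property (a) holds for each $P_L$ and passes to the limit.

(b) Invariance follows from $\tau_{t+t'}=[(e^{t'})_*\tau_t]$ and the averaging over $t$. The variables $-\log\tau_t(\phi(e\,\cdot))=\log w_t-\log w_{t+1}$ are uniformly integrable by the bounds above. Their mean over $Z\times[0,L]$ telescopes to
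$$\frac1L\Big(\int_L^{L+1}-\int_0^1\Big)\int-\log w_t\,d\hat\nu\,dt,$$
which is at least $\delta/2-o(1)$ by Proposition \ref{dimension}.

(c) The pairs $(Fz,\tau_t(Fz))$ and $(z,\tau_t(z))$ have the same law. Up to normalization, $\tau_t(Fz)$ is the image of $\tau_t(z)$ under $v\mapsto e^t(\og_0(x+e^{-t}v)-\og_0x)$. These maps are $\|\og_0\|$-bi-Lipschitz. As $t\to\infty$ they converge to $D_x\og_0$, uniformly for bounded $v$ and for $\og_0$ in a compact set. This proves invariance.

It also shows that $w_t(Fz)/w_t(z)$ converges in law to $\tau(\phi\circ D_x\og_0)$. The logarithm of this ratio has mean zero. By \eqref{cover} for $\nu_\og$ and $\nu_{\sigma\og}$, the ratio and its inverse have $\nu_\og$-integral at most $C\|\og_0\|^D$. So the logarithms are uniformly integrable, and the mean remains zero in the limit.

(d) Given $(z,\tau)$, let $Q$ be a uniformly random translate of $[0,1)^D$ containing $0$, and choose $v$ with law $\tau|_Q/\tau(Q)$. It suffices to show that $(z,[\tau-v])$ again has law $P$.

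For $\tau=\tau_t(z)$, this procedure lays down a random grid of mesh $e^{-t}$ and resamples $x$ from $\nu_\og$ inside its cell. The new point $y=x+e^{-t}v$ has law $\nu_\og$, so $((\og,y),[\tau-v])$ has law $P_L$. Also $|y-x|\to0$ as $t\to\infty$. Finally, the procedure is weakly continuous at each $\tau$ with $0\in\supp\tau$, because $\tau(Q)>0$ and $\tau(\partial Q)=0$ for almost every $Q$. Pass to the limit.
\end{proof}

\subsection{Additional invariance}

\begin{proposition}\label{invariance}
We have $\ld_2<0$. With positive $P$-probability, $\tau$ is invariant under all translations along $E^u(z)$.
\end{proposition}

The proof uses one fact about arbitrary measures in the plane.

\begin{lemma}\label{product}
Let $\tau$ be a Radon measure on $\R^2$. For $\tau$-a.e.\ $p$, every vague limit of measures
$$c_j\diag(\pm1,R_j)_*(\tau-p),\qquad c_j>0,\quad|R_j|\to\infty,$$
is a product measure.
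\end{lemma}

\begin{proof}
Disintegrate $\tau=\int\tau_y\times\delta_y\,d\theta(y)$, with $\theta$ finite and each $\tau_y$ Radon. By the Lebesgue--Besicovitch differentiation theorem and separability, $\theta$-a.e.\ point is a $\theta$-Lebesgue point of $y\mapsto\tau_y(\varphi)$ for all $\varphi\in C_c(\R)$ at once. For $\tau$-a.e.\ $p=(p_1,p_2)$, the point $p_2$ has this property and $p_1\in\supp\tau_{p_2}$. Translate so that $p=0$. After passing to a subsequence and reflecting, we may take the sign to be $+$. Call the limit $\tau'$.

Let $\varphi,\psi\in C_c(\R)$ with $\supp\psi\subset[-k,k]$, and let $I_j=\{|R_jy|\le k\}$. Then
$$c_j\int\varphi(u)\psi(R_jy)\,d\tau(u,y)=\tau_0(\varphi)\,c_j\int\psi(R_jy)\,d\theta(y)+o\big(c_j\theta(I_j)\big).$$
Fix $\varphi_0\ge0$ with $\varphi_0(0)>0$, so that $\tau_0(\varphi_0)>0$. The sequence $c_j\int_{I_j}\tau_y(\varphi_0)\,d\theta$ is bounded, by vague convergence, and is asymptotic to $\tau_0(\varphi_0)c_j\theta(I_j)$. Hence the error term tends to zero. It follows that $\tau'(\varphi\otimes\psi)=\tau_0(\varphi)\,\tau'(\varphi_0\otimes\psi)/\tau_0(\varphi_0)$.
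\end{proof}

\begin{proof}[Proof of Proposition \ref{invariance}]
{\bf Step 1: The exponents are distinct.} Apply Birkhoff's theorem to the two cocycles in Lemma \ref{tangent}(b) and (c). It gives functions $\gamma\ge0$ and $\chi$ such that almost surely
$$\log\tau(B(0,e^t))=\gamma t+o(|t|)\quad(t\to\pm\infty),\qquad \tfrac1n\log\tau(\phi\circ D_xf^n_\og)\to\chi\quad(n\to\infty),$$
with $0<\int\gamma\,dP<\infty$ and $\int\chi\,dP=0$. If $\ld_2>0$, then $\phi\circ D_xf_\og^n$ is supported in a ball of radius $e^{-\ld_2n+o(n)}$. This gives $\chi\le-\ld_2\gamma$, which is impossible. So $\ld_2\le0<\ld_1$, and \eqref{random} applies.

\step{Step 2: $\tau$ is a product.} Use measurably chosen unit vectors in $E^u(z)$ and $E^s(z)$ as coordinates on $T_xM$. Let $\tilde F$ be dilation by $\|D_x\og_0|_{E^u(z)}\|^{-1}$ followed by $\hat F$. This map is invertible. It preserves $P$, because the conditional law of $\tau$ given $z$ is dilation invariant.

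In these coordinates $\tilde F^{-n}$ acts on $\tau$, up to a scalar, by $\diag(\pm1,R_n)$ with $|R_n|\to\infty$. By Poincar\'e recurrence, almost every $\tau$ is therefore a vague limit of measures $c_j\diag(\pm1,R_{n_j})_*\tau$.

Let $\mathcal B$ be the set of $(z,\tau)$ for which $\tau$ is either a product or not a limit of measures $c_j\diag(\pm1,R_j)_*\tau$ with $|R_j|\to\infty$. Lemmas \ref{product} and \ref{tangent}(d) give $P(\mathcal B)=1$. Hence almost surely $\tau=\tau^u\times\tau^s$ along $E^u(z)\oplus E^s(z)$.

\step{Step 3: The exponents balance.} Birkhoff's theorem for dilations, applied to each factor, gives $\gamma_u,\gamma_s\ge0$ with $\gamma_u+\gamma_s=\gamma$ and
$$\log\tau^u([-e^t,e^t])=\gamma_ut+o(|t|),\qquad \log\tau^s([-e^t,e^t])=\gamma_st+o(|t|)\qquad(t\to\pm\infty).$$
The preimage of a fixed ball under $D_xf^n_\og$ lies between two centred boxes with sides $e^{-\ld_1n+o(n)}$ and $e^{-\ld_2n+o(n)}$. So $\chi=-\ld_1\gamma_u-\ld_2\gamma_s$, and
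\begin{equation}\label{balance}
\ld_1\int\gamma_u\,dP+\ld_2\int\gamma_s\,dP=0.
\end{equation}
If $\gamma_s$ vanished almost surely, then so would $\gamma_u$, and hence $\gamma$. Thus $P(\gamma_s>0)>0$.

\step{Step 4: Change the future.} Fix a typical triple (past, $x$, $\tau$). By Lemma \ref{tangent}(a), Step 2 holds for almost every future. By \eqref{random}, $\tau$ is therefore also a product along $E^u(z)\oplus E'$ for some line $E'\ne E^s(z)$.

In the coordinates $(u,y)$ of Step 2, write $E'=\{u=\alpha y\}$ with $\alpha\ne0$. Thus $\tau$ is a product in the coordinates $(u,y)$ and in the coordinates $(u-\alpha y,y)$. Comparing the two disintegrations over $y$, we find that the measures $\tau^u-\alpha y$ are proportional to one fixed measure for $\tau^s$-a.e.\ $y$. By continuity this holds for all $y\in\supp\tau^s$, including $y=0$. So the closed subgroup
$$\{t\in\R:\ \tau^u-t\text{ is proportional to }\tau^u\}$$
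contains $\alpha\supp\tau^s$.

Suppose that $\gamma_s>0$. Then $\tau^s$ has no atom at $0$, so its support accumulates at $0$ and the subgroup is $\R$. The factor of proportionality is a continuous character, so $\tau^u$ is a multiple of $e^{bu}du$. Since $\gamma_u<\infty$, we have $b=0$. Thus $\tau^u$ is a multiple of Lebesgue measure on the event $\{\gamma_s>0\}$. In particular $\gamma_u=1$ there, and \eqref{balance} gives $\ld_2<0$.
\end{proof}

\subsection{Bounded distortion and tubes}\label{tubes}

Let $h=(h_0,h_1,\dots)$ be a sequence of $C^2$ diffeomorphisms, let $p\in M$, and let $v\in T_pM$ be a unit vector. Put $h^k=h_{k-1}\circ\dots\circ h_0$ and
$$p_k=h^kp,\qquad a_k=|D_ph^kv|,\qquad v_k=D_ph^kv/a_k,\qquad b_k=a_k/|\det D_ph^k|.$$
Complete $v_k$ to orthonormal frames $(v_k,v_k^\perp)$ in which each $D_{p_k}h_k$ has positive determinant. Thus $a_k$ measures expansion along $v$, and $b_k$ measures contraction transverse to it.

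\begin{definition}
Let $c>0$ and $\ep=c/20$. The triple $(h,p,v)$ is \emph{$K$-tempered at rate $c$} if for all $0\le k\le j$,
$$\|h_j\|\le Ke^{\ep j}\qquad\text{and}\qquad\min(a_j/a_k,\ b_j/b_k)\ge K^{-1}e^{c(j-k)-\ep j}.$$
\end{definition}

For a tempered triple, $C$, $\rho_0$ and the constants implicit in $O(\cdot)$ and $\asymp$ depend only on $K$, $c$ and $M$.

\begin{lemma}[Bounded distortion]\label{distortion}
Let $(h,p,v)$ be tempered, $n\ge1$ and $\rho\le\rho_0$. Put $G=(h^n)^{-1}\circ\pi$, and let $y\in\R^D$ satisfy $|y-p_n|\le\rho/b_n$. Then:
\begin{enumerate}[label=(\alph*)]
\item In the frames above, $D_{p_n}(h^n)^{-1}=b_n\begin{pmatrix}(a_nb_n)^{-1}&\beta\\0&1\end{pmatrix}$ with $|\beta|\le C$. Moreover $\|D_yG-D_{p_n}G\|\le C\rho b_n$.
\item $|h^kG(y)-p_k|\le Ce^{-ck/2}$ for $0\le k\le n$.
\item $|\det D_y(h^n)^{-1}|\asymp b_n/a_n$ if $y\in M$.
\end{enumerate}
\end{lemma}

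\begin{proof}
The matrix $A_k=(D_{p_k}h_k)^{-1}$ is upper triangular, with diagonal $(a_k/a_{k+1},\,b_{k+1}/b_k)$ and corner entry $\beta_k$. Both $|\beta_k|$ and $b_k/b_{k+1}$ are at most $Ke^{\ep k}$. Multiplying,
$$A_k\cdots A_{j-1}=\frac{b_j}{b_k}\begin{pmatrix}\dfrac{a_kb_k}{a_jb_j}&\displaystyle\sum_{i=k}^{j-1}\frac{a_kb_k}{a_ib_i}\frac{b_i}{b_{i+1}}\beta_i\\[2mm]0&1\end{pmatrix}.$$
The $i$-th term of the sum is $O(e^{-2c(i-k)+4\ep i})$. Hence $\|A_k\cdots A_{j-1}\|\le C_1e^{4\ep k}b_j/b_k$, and $|\beta|\le C$.

Let $g_k=h_k^{-1}\circ\pi$ and $G_k=g_k\circ\dots\circ g_{n-1}$, so that $G_0=G$ and $G_n$ is the identity. We show by downward induction on $k$ that $\|DG_k\|\le2C_1e^{4\ep k}b_n/b_k$ on the ball. The hypothesis for the indices $j>k$ gives
\begin{equation}\label{shadow}
|G_j(y)-p_j|\le2C_1e^{4\ep j}\rho/b_j.
\end{equation}
Now telescope:
$$D_yG_k-D_{p_n}G_k=\sum_{j=k}^{n-1}\big(D_{p_{k+1}}g_k\cdots D_{p_j}g_{j-1}\big)\big(D_{G_{j+1}(y)}g_j-D_{p_{j+1}}g_j\big)D_yG_{j+1}.$$
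The first bracket has the same norm as $A_k\cdots A_{j-1}$. So the sum has norm at most
$$C\rho\,e^{4\ep k}\frac{b_n}{b_k}\sum_je^{9\ep j}\frac{b_j}{b_{j+1}^2}\le C\rho\,e^{4\ep k}\frac{b_n}{b_k}\sum_je^{(11\ep-c)j}\le C\rho\,e^{4\ep k}\frac{b_n}{b_k}.$$
For small $\rho_0$ this closes the induction. The case $k=0$ gives (a), and \eqref{shadow} gives (b). Finally, $\log|\det Dh_k^{-1}|$ has Lipschitz constant $O(\|h_k\|^4)=O(e^{4\ep k})$, so (c) follows from (b) by summation.
\end{proof}

For $\rho\le\rho_0/2$, define the \emph{tube} $T=T_n(p,\rho)\subset M$ as the image of the embedding
$$\Psi(w_1,w_2)=G\big(p_n+(w_1v_n+w_2v_n^\perp)/b_n\big),\qquad (w_1,w_2)\in[-\rho,\rho]^2.$$
Its \emph{fibres} are the level curves of $\xi=w_1\circ\Psi^{-1}$, and its \emph{axis} is the vector $\be=\beta v+v_0^\perp$. Let $\rho\le\rho_0/40$, and let $n$ be so large that $(a_nb_n)^{-1}\le\rho$; this threshold depends only on $K$, $c$ and $\rho$. Then the following hold.
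\begin{enumerate}[label=(T\arabic*)]
\item We have $1\le|\be|\le C$ and $\measuredangle(\be,\R v)\ge1/C$. Moreover $\partial_2\Psi=\be+O(\rho)$ and $\Psi(w)=p+w_2\be+O(\rho^2)$.
\item We have $\vol(T)\asymp\rho^2/(a_nb_n)$ and $|\nabla\xi|\asymp a_nb_n$.
\item Let $X\subset M$ be a set of points, each with a vector that makes it $K$-tempered for the same sequence $h$. There are points $p^i\in X$ such that the tubes $T_n(p^i,\rho)$ are disjoint and the tubes $T_n(p^i,20\rho)$ cover $X$.
\end{enumerate}
Property (T1) follows from part (a) of the lemma, which also gives $\partial_1\Psi=O(\rho)$. Property (T2) follows from (c) and the identity $|\nabla\xi|=|\partial_2\Psi|/|\det D\Psi|$. For (T3), note that $h^nT$ lies between $M\cap B(p_n,\rho/2b_n)$ and $B(p_n,2\rho/b_n)$, and apply Vitali's $5r$-covering lemma to the balls $B(p_n,2\rho/b_n)$. Properties (T1) and (T2) hold for the enlarged tubes as well.

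\subsection{Absolute continuity}\label{ac}

\begin{proposition}\label{abscont}
The measure $\nu$ is absolutely continuous with respect to $m$.
\end{proposition}

In this subsection the rate is $c=\min(\ld_1,-\ld_2)$. We first use the dynamics to stretch the invariance of Proposition \ref{invariance} to unit scale.

\begin{lemma}\label{curve}
Every Borel set of full $\nu$-measure meets some $C^1$ arc of $M$ in a set of positive length.
\end{lemma}

\begin{proof}
{\bf Step 1: Good times.} Put $\zeta(z)=\log\big(|\det D_x\og_0|/\|D_x\og_0|_{E^s(z)}\|\big)$ and $S_n=\sum_{k<n}\zeta\circ F^k$. Then $\int\zeta\,d\hat\nu=\ld_1$.

The \emph{backward triple} of $z$ consists of the sequence $(\og_{-1}^{-1},\og_{-2}^{-1},\dots)$, the point $x$ and a unit vector in $E^s(z)$. It has $a_k=e^{-\ld_2k+o(k)}$, $b_k=e^{\ld_1k+o(k)}$ and $\|h_k\|=e^{o(k)}$, so almost surely it is $K$-tempered for some $K$. For the backward triple of $F^nz$ we have
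$$(h^n)^{-1}=f^n_\og,\qquad p_n=x,\qquad v_n\in E^s(z),\qquad b_n=e^{S_n(z)}.$$

Let $4q>0$ be the probability in Proposition \ref{invariance}. Choose a compact set $Z_0\subset Z$ with $\hat\nu(Z_0)>1-q$ on which $E^u$ and $E^s$ are continuous. Let $\alpha>0$ be the least angle between them on $Z_0$. Choose a compact set $\mathcal K\subset Z_0\times\cM$ with $P(\mathcal K)>2q$ on which $\tau$ is invariant along $E^u(z)$.

Let $Y$ be a compact subset of the given set. Call $(z,n)$ \emph{good} if
\begin{enumerate}[label=(\roman*)]
\item the backward triple of $F^nz$ is $K$-tempered, and $\zeta(F^nz)\le K$;
\item for every $r>0$, the map $f^n_\og$ sends at least half of the $\nu_\og$-mass of $B(x,r)$ into $Y$.
\end{enumerate}
The maximal inequality of Besicovitch says that, for a finite measure $\theta$ on $\R^D$ and a Borel set $X$, the centres of the balls in which $X$ has $\theta$-density above $1/2$ form a set of measure at most $C_D\theta(X)$. Applied to $\nu_\og$, it shows that (ii) fails with probability at most $C_D\nu(M\setminus Y)$. The functions $\zeta\circ F^n$ are integrable and identically distributed, so we can fix $K$ and $Y$ such that
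\begin{equation}\label{bad}
\int_{\{z:\ (z,n)\text{ is not good}\}}|\zeta(F^nz)|\,d\hat\nu<q\ld_1/4\qquad\text{for every }n.
\end{equation}
Then fix $\rho\le\rho_0$ with $C\rho<\frac12\sin\alpha$, where $C$ is the constant of Lemma \ref{distortion}.

\step{Step 2: Match scales with times.} By Birkhoff's theorem, for all but a proportion $o(1)$ of the pairs $(z,t)\in Z\times[0,L]$ there is an integer $1\le n<2L/\ld_1$ with
$$S_n(z)\le t+\log\rho<S_{n+1}(z).$$
For given $(z,n)$, these $t$ form an interval of length at most $|\zeta(F^nz)|$. By \eqref{bad}, for all but a proportion $q/2+o(1)$ of the pairs, there is such an $n$ with $(z,n)$ good.

On the other hand, each neighborhood of $\mathcal K$ has $P_{L_i}$-measure greater than $2q$ for large $i$. We can therefore find good pairs $(z_j,n_j)$ with $z_j=(\og^j,x_j)\in Z_0$, and numbers $t_j$, such that
$$(z_j,\tau_{t_j}(z_j))\to(z,\tau)\in\mathcal K,\qquad r_j:=e^{S_{n_j}(z_j)-t_j}\in[e^{-K}\rho,\rho].$$

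\step{Step 3: Pass to the limit.} On the closed unit ball of $\R^D$ define $\Phi_j(u)=f^{n_j}_{\og^j}\pi(x_j+e^{-t_j}u)$. By Lemma \ref{distortion}(a), $\|D_0\Phi_j\|\le Cr_j$ and $\|D_u\Phi_j-D_0\Phi_j\|\le C\rho r_j$. The matrix in that lemma shows that $D_0\Phi_j$ multiplies lengths in $E^u(z_j)$ by at least $r_j\sin\alpha$. So a subsequence converges uniformly to a Lipschitz map $\Phi$ into $M$, which is bi-Lipschitz on each segment parallel to $E^u(z)$.

By (ii), $\tau_{t_j}(z_j)(\Phi_j^{-1}Y)\ge1/2$. Since $Y$ is closed, $\tau(\Phi^{-1}Y)\ge1/2$. Since $\tau$ is invariant along $E^u(z)$, Fubini's theorem gives a segment in this direction that meets $\Phi^{-1}Y$ in positive length. Its image is a Lipschitz curve that meets $Y$ in positive length. Finally, a Lipschitz curve is covered, up to a set of zero length, by countably many $C^1$ arcs \cite[3.2.29]{Fe}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{abscont}]
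By the theorems of Birkhoff and Oseledets, together with \eqref{random}, $\nu$-almost every $x$ has the following property. For each unit $v\in T_xM$ and almost every future $\og$, we have $\cE_n(\og,x)\to\nu$, and $(\og,x,v)$ is $K$-tempered for some $K$. Lemma \ref{curve} gives a $C^1$ arc $I$ on which these points have positive length. Let $v(x)$ be its unit tangent vector.

By Fubini and Egorov, for almost every $\og$ there are $K$ and a set $X\subset I$ of positive length such that $(\og,x,v(x))$ is $K$-tempered for $x\in X$, and $\cE_n(\og,x)\to\nu$ uniformly on $X$. Fix $\rho$ small in terms of $K$. Shorten $I$ so that $v$ varies by at most $\rho$, keeping $X$ of positive length. For large $n$, let $T^i=T_n(p^i,\rho)$ be the tubes given by (T3), and let $U_n$ be their union.

By (T1), the arc $I$ meets each fibre of $T_n(p^i,20\rho)$ at most once, and at an angle bounded below. So $\xi$ is injective on the part of $I$ in this tube, and by (T2) its derivative along $I$ has size at least $a_nb_n/C$. That part therefore has length at most $C\rho/(a_nb_n)\le C\vol(T^i)/\rho$. Summing over $i$,
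$$\vol(U_n)\ge\rho\,\mathrm{length}(X)/C.$$
Hence a set of points $y$ of positive volume lies in infinitely many $U_n$. By Lemma \ref{distortion}(b), $\nu$ is a limit point of $\cE_n(\og,y)$ for each such $y$.

By Birkhoff's theorem, $\lim\cE_n(\og,y)$ exists $\PP\times m$-almost everywhere and has mean $m$. We have shown that it equals $\nu$ with positive probability. So $\nu$ is at most a constant multiple of $m$.
\end{proof}

\subsection{Ergodicity}

\begin{proposition}\label{ergodic}
The stationary measure $m$ is ergodic.
\end{proposition}

\begin{lemma}\label{uniform}
Let $x_0$ have infinite orbit. There are $K$ and a neighborhood $V$ of $x_0$ such that, for each $x\in V$ and each unit $v\in T_xM$, the triple $(\og,x,v)$ is $K$-tempered at rate $\ld$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $\ep=\ld/20$ and $\varrho=dm/d\vol$, and consider the continuous function $J(x)=\int\log|\det D_xf|\,d\mu(f)$. If $\nu\in\cA$ is ergodic, Proposition \ref{abscont} shows that
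$$\log|\det D_xf^n_\og|=\log\varrho(x)-\log\varrho(f^n_\og x)\qquad\PP\times\nu\text{-almost surely}.$$
The right side is bounded in probability, so Birkhoff's theorem gives $\nu(J)=0$. By Proposition \ref{countable}, this holds for all $\nu\in\cA$.

Apply Proposition \ref{empirical} to $\{\theta:|\theta(J)|<\ep/8\}$, and Lemma \ref{lln} to $X_k=\log|\det D_{f^k_\og x}\og_k|$. We obtain $V$ and $C$ such that, for each $x\in V$, with probability at least $0.9$,
$$\big|\log|\det D_xf^n_\og|\big|\le\ep n/4+C\qquad\text{for all }n.$$
After increasing $C$, the Borel--Cantelli lemma gives $\ell_n\le\ep n+C$ for all $n$ with probability at least $0.9$. Combine these two events with Proposition \ref{positive} for the parameters $\ep/2$ and $0.1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ergodic}]
Suppose that $M=A\sqcup A'$, where both sets have positive measure and are invariant modulo null sets under $\mu$-almost every map. We construct a family of tubes lying almost entirely in $A$, and a family lying almost entirely in $A'$, which cross each other.

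\step{Step 1: Choice of a ball.} The supports of $m|_A$ and $m|_{A'}$ cover $M$. Their intersection is uncountable, because a countable set cannot disconnect a surface. By Proposition \ref{countable}, it contains a point $x_0$ with infinite orbit. Take $K$ and $V$ from Lemma \ref{uniform}. Fix $\rho$ small in terms of $K$, with $B=M\cap B(x_0,\rho^2)\subset V$.

Let $\eta>0$ be small. Choose compact sets $Y\subset A$ and $Y'\subset A'$ with $m(M\setminus(Y\cup Y'))<\eta$. Take $n$ so large that (T1)--(T3) hold and $2\rho/b_n<\dist(Y,Y')$ for every $K$-tempered triple. The positive constants $c_1,c_2$ below do not depend on $\eta$ or $n$.

\step{Step 2: The first family.} Take a unit vector $u\in T_{x_0}M$, and let $v(x)$ be its normalized projection to $T_xM$. Consider the pairs $(\og,x)$ such that $x\in A\cap B$, the triple $(\og,x,v(x))$ is $K$-tempered, and $f^n_\og x\in Y$. They have $\PP\times m$-measure at least $\frac12m(A\cap B)-\eta$.

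By Fubini and the pigeonhole principle, there are a word $\og$, for which $f^n_\og$ preserves $A$ modulo null sets, and a set $X$ of such points $x$ with $m(X)\ge c_1$ on which the axis $\be$ varies by at most $\rho$. Since $m\ll\vol$, the volume of $X$ is also bounded below. So (T2) and (T3) give disjoint tubes of size $\rho$, centred in $X$, whose union $U$ has volume at least $c_2$. The set $f^n_\og U$ misses $Y'$ by the choice of $n$. By the invariance of $m$ and $A$, it follows that $m(U\setminus A)<\eta$.

\step{Step 3: The second family.} Repeat Step 2 for $A'$ and $Y'$, now taking $u$ in the direction of the projection to $T_{x_0}M$ of one of the axes just found. We obtain a disjoint union $U'$ of tubes with $\vol(U')\ge c_2$ and $m(U'\setminus A')<\eta$. Thus
\begin{equation}\label{small}
m(U\cap U')<2\eta.
\end{equation}

\step{Step 4: The families cross.} Take a tube $T$ of the first family and a tube $T'$ of the second. By (T1), their axes $\be,\be'$ span lines at an angle at least $1/C$. Their fibres have the form
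$$w\mapsto x_0+w\be+O(\rho^2),\qquad w'\mapsto x_0+w'\be'+O(\rho^2),\qquad |w|,|w'|\le\rho.$$
Project to $T_{x_0}M$, which is injective on $M$ near $x_0$. The difference of the two curves is then within $O(\rho^2)$ of a linear map of $(w,w')$ with bounded inverse. As $\rho$ is small, it has a zero by Brouwer's theorem.

So every fibre of $T$ meets every fibre of $T'$. In other words, $(\xi,\xi')$ maps $T\cap T'$ onto $[-\rho,\rho]^2$. The area formula and (T2) give
$$4\rho^2\le\int_{T\cap T'}|\nabla\xi|\,|\nabla\xi'|\,d\vol\le C\rho^4\,\frac{\vol(T\cap T')}{\vol(T)\,\vol(T')}.$$
Summing over all pairs of tubes yields $\vol(U\cap U')\ge c_2^2/(C\rho^2)$. Since $\vol\ll m$, this contradicts \eqref{small} for small $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
An ergodic $\nu\in\cA$ is absolutely continuous with respect to the ergodic measure $m$, by Propositions \ref{abscont} and \ref{ergodic}. Birkhoff's theorem then gives $\nu=m$. Proposition \ref{countable} extends this to every $\nu\in\cA$.
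\end{proof}

\section{Equidistribution and orbit closures}\label{orbits}

We now allow any $N$ in the definition of uniform expansion. The preceding sections apply to $\mu^{(N)}$.

\begin{proof}[Proof of Theorem C]
Proposition \ref{positive} for $\mu^{(N)}$ shows that the top exponent of $\nu$ is at least $\ld/N$. If $\nu$ has an atom, it is finitely supported, by the maximal atom argument of Section \ref{margulis}. Otherwise it is a nonatomic $\mu^{(N)}$-stationary measure, and $\nu=m$ by Proposition \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem D]
If $N=1$, Propositions \ref{empirical} and \ref{main} say that $\cE_n(\og,x)\to m$ almost surely.

In general, let $\Gamma'$ be the semigroup generated by $\supp\mu^{(N)}$, and let $O$ be a finite $\Gamma'$-orbit. If $g$ and $g'$ are words in $\supp\mu$ whose lengths add up to a multiple of $N$, then $g'gO=O$. So $gO$ depends only on the length of $g$ modulo $N$, and $O$ lies in a finite $\Gamma$-invariant set. Every element of $\Gamma$ permutes that set. Hence, if $\Gamma x$ is infinite, each point $f^i_\og x$ has infinite $\Gamma'$-orbit.

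For each $0\le i<N$, the case $N=1$ now shows that $(f_\og^{i+kN}x)_{k\ge0}$ equidistributes almost surely. Averaging over $i$ gives $\cE_n(\og,x)\to m$. Taking expectations gives the Ces\`aro convergence, and $\Gamma x$ is dense because $m$ has full support.
\end{proof}

\end{document}
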